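\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title[Nonlinear enhanced dissipation on the unit sphere]{Nonlinear enhanced dissipation and its sharp threshold for the two-jet Kolmogorov type flow on the unit sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier--Stokes equations on the unit sphere near the two-jet Kolmogorov type flow, for vorticity perturbations whose $L^2$-norm $\eps$ is small independently of the viscosity $\nu$. We show that the nonzonal part of the solution, modulo spherical harmonics of degree two, is dissipated on the time scale $T=\nu^{-1/2}+\eps^{2/3}\nu^{-1}$. For the freely decaying flow this holds in time average with no relation between $\eps$ and $\nu$. The decay is exponential, up to a remainder of higher order, in a range of amplitudes extending beyond $\nu^{3/4}$. Under a discrete symmetry it is exponential for all small amplitudes. We also treat the stationary forced flow, on a shorter time interval when there is no symmetry. Rossby waves trapped near the poles show that the exponential rate $1/T$ is optimal up to logarithms. In particular, the $L^2$ threshold exponent for decay at the linear rate $\sqrt\nu$ is exactly $3/4$.
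\end{abstract}

\maketitle

\section{Introduction} \label{S:Intro}

\subsection{Problem settings and main results}
This paper deals with the Navier--Stokes equations on the unit sphere $S^2\subset\mathbb{R}^3$, with the viscous term given by the deformation tensor as in \cite{Miu21}. We write $\theta$ for the colatitude, $\varphi$ for the longitude, and
\begin{align*}
z=x_3=\cos\theta,\quad \Omega=3z^2-1,\quad A=\Delta+2,\quad \{f,g\}=\partial_\varphi f\,\partial_zg-\partial_zf\,\partial_\varphi g.
\end{align*}
For $0<\nu\le1$ and $\sigma\in\{0,1\}$, the problem for the vorticity $\zeta$ is
\begin{align} \label{E:NS}
\partial_t\zeta+\{\Delta^{-1}\zeta,\zeta\}=\nu A\zeta+4\sigma\nu\Omega,\qquad \zeta(0)=\Omega+\omega_0.
\end{align}
When $\omega_0=0$, the solution is the stationary two-jet Kolmogorov type flow $\Omega$ if $\sigma=1$, and the freely decaying flow $e^{-4\nu t}\Omega$ if $\sigma=0$.

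Let $\Pi_n$ be the orthogonal projection onto the space $E_n$ of spherical harmonics of degree $n$, and let $\|\cdot\|$ be the norm of $L^2(S^2)$. We always assume that
\begin{align} \label{E:Data}
\omega_0\in L^2(S^2)\text{ is real},\qquad \Pi_0\omega_0=\Pi_1\omega_0=0,\qquad \|\omega_0\|\le\eps.
\end{align}
The condition on $\Pi_1\omega_0$ says that the angular momentum vanishes, and it is preserved in time. By the standard two-dimensional theory, \eqref{E:NS} has a unique solution in $C([0,\infty);L^2)\cap L^2_{loc}([0,\infty);H^1)$, which is smooth for $t>0$.

The linearization of \eqref{E:NS} at $\Omega$ is
\begin{align*}
\partial_t\omega+z\partial_\varphi B\omega=\nu A\omega,\qquad B=I+6\Delta^{-1}.
\end{align*}
The operator $z\partial_\varphi B$ annihilates the zonal functions and $E_2$. These are removed by the projection $\Q=(I-\cP_0)\Pi_{\ge3}$, where $\cP_0$ is the average in $\varphi$. Miura \cite{Miu21} proved enhanced dissipation for $\Q\omega$, and Maekawa and Miura \cite{MaeMiu} obtained the rate $e^{-c\sqrt\nu\,t}$. Our aim is to determine what remains of this effect in the nonlinear problem \eqref{E:NS}. The answer is expressed by the time scale
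\begin{align} \label{E:T}
T=\nu^{-1/2}+\eps^{2/3}\nu^{-1}.
\end{align}

In the nonlinear problem the axis of the jets can move. The function $\Pi_2\zeta(t)$ is a traceless quadratic form restricted to $S^2$. We will see in Lemma \ref{L:Shape} that its largest eigenvalue stays simple. Let $\be(t)$ be the corresponding unit eigenvector, continuous in $t$ and close to $\be_3=(0,0,1)$ at $t=0$. We define $\Q_t$ in the same way as $\Q$, with $\be(t)$ in place of $\be_3$. Thus $\|\Q_t\zeta(t)\|$ is the distance from $\zeta(t)$ to the sum of $E_2$ and the space of functions axisymmetric about $\be(t)$.

We work on a time interval $[0,t_*]$. If $\sigma=0$, or if $\omega_0$ is invariant under some nontrivial rotation about $\be_3$, we take the full viscous time $t_*=\nu^{-1}$. In the remaining case the force acts about $\be_3$ while $\be(t)$ may drift, and we set
\begin{align} \label{E:tstar}
t_*=\min\{\nu^{-1},\,\eps^{-9/10},\,\nu^{-1/2}\eps^{-1/10}\}.
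\end{align}
In the following theorems, $\eps_0$, $\delta_0$, $c$, and $C$ are positive absolute constants.

\begin{theorem} \label{T:Mean}
Let $0<\nu\le1$ and $0<\eps\le\eps_0$, and let $\omega_0$ satisfy \eqref{E:Data}. Then
\begin{align*}
\frac1t\int_0^t\|\Q_s\zeta(s)\|^2\,ds\le C\left(\frac Tt+\eps^{1/3}\right)\eps^2,\qquad 0<t\le t_*.
\end{align*}
\end{theorem}

Note that $\nu T\to0$ when $\eps$ and $\nu$ tend to zero in any manner. Hence, for the freely decaying flow, relaxation long before the viscous time requires no smallness relative to $\nu$ and no regularity beyond $L^2$.

The next theorem gives decay at each time. We call $\omega_0$ \emph{dihedral} if it is invariant under the rotation by $2\pi/3$ about the $x_3$-axis and the rotation by $\pi$ about the $x_1$-axis. In that case $\Q_t=\Q$.

\begin{theorem} \label{T:Exp}
Let $0<\nu\le1$ and $0<\eps\le\eps_0$, and let $\omega_0$ satisfy \eqref{E:Data}.
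\begin{enumerate}
\item If $\eps\le\nu^{3/4-\delta_0}$, then
\begin{align*}
\|\Q_t\zeta(t)\|\le C\eps\bigl(e^{-ct/T}+\eps^{\delta_0}\bigr),\qquad 0\le t\le t_*.
\end{align*}
\item If $\omega_0$ is dihedral, then, with no relation between $\eps$ and $\nu$,
\begin{align*}
\|\Q\zeta(t)\|\le C\eps\,e^{-ct/T}
\end{align*}
for $0\le t\le\nu^{-1}$ when $\sigma=0$, and for all $t\ge0$ when $\sigma=1$.
\end{enumerate}
\end{theorem}

The second term of \eqref{E:T} cannot be removed.

\begin{theorem} \label{T:Low}
Let $\sigma\in\{0,1\}$ and $C\nu^{3/4}\le\eps\le\eps_0$. There is a dihedral $\omega_0$ satisfying \eqref{E:Data} such that $\|\Q\omega_0\|\ge c\nu\eps^{-1/3}/\log(1/\eps)$ and
\begin{align*}
\|\Q\zeta(t)\|\ge c\|\Q\omega_0\|\qquad\text{for}\quad 0\le t\le \frac{cT}{\{\log(\eps^{4/3}/\nu)\}^{5}}.
\end{align*}
\end{theorem}

In this range of $\eps$ it follows that $T$ in Theorem \ref{T:Exp} (2) is optimal up to a factor $\{\log(1/\nu)\}^6$. The two theorems also determine the threshold for the linear rate. By Theorem \ref{T:Exp} (1), the estimate
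\begin{align} \label{E:Thres}
\|\Q_t\zeta(t)\|\le C\|\omega_0\|\bigl(e^{-c\sqrt\nu\,t}+\|\omega_0\|^{\delta}\bigr),\qquad 0\le t\le t_*,
\end{align}
holds with $\delta=\delta_0$ whenever $\|\omega_0\|\le\nu^{3/4}$ and $\nu$ is small. On the other hand, for any $\gamma<3/4$ and any $c,C,\delta>0$, it fails for some $\|\omega_0\|\le\nu^\gamma$ once $\nu$ is small. To see this, apply Theorem \ref{T:Low} with $\eps=\nu^{\gamma'}$, where $\gamma\le\gamma'<3/4$ and $1-4\gamma'/3<\gamma'\delta$.

\begin{remark} \label{R:Limits}
A remainder of higher order is to be expected for general data. Nonzonal steady Euler flows other than those in $E_2$ accumulate at $\Omega$ \cite{Nua}, and on the square torus such flows produce quadratic corrections that last until the viscous time \cite{CEW}. We have not optimized the remainders, and the proof gives $\delta_0=10^{-4}$. Under the assumption of Theorem \ref{T:Exp} (1), the time \eqref{E:tstar} is at least $\min\{\nu^{-1},c\eps^{-1/11}T\}$, so it covers the phase of exponential decay.

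We do not prove decay at each time for general data with $\eps>\nu^{3/4-\delta_0}$. Also, the nonzonal part in Theorem \ref{T:Low} is smaller than $\eps$, so that theorem shows the optimality of Theorem \ref{T:Exp} but not of Theorem \ref{T:Mean}.
\end{remark}

\subsection{Outline of the proofs}
At distance $r$ from a pole, the differential rotation of $\Omega$ is of order $r^2$. It competes with the diffusion rate $\nu/r^2$ and with the vorticity $\eps/r$ of a perturbation concentrated at that scale. Mixing therefore dominates at wavenumbers below $K\simeq\min\{\nu^{-1/4},\eps^{-1/3}\}$, and $T\simeq(\nu K^2)^{-1}$ is the viscous time at this wavenumber.

To turn this into a proof we do not use the viscous semigroup. Instead, we establish a space-time estimate for the \emph{inviscid} linearized equation which controls the wavenumbers below $K$ by those above $K$. Both the viscous and the nonlinear terms are then treated as forces, and the high wavenumbers are controlled by the energy-enstrophy identity. The space-time estimate rests on the fact that the symmetrization of $zB$ is a Jacobi matrix with increasing entries. The component in $E_2$ is invisible to the energy-enstrophy identity. We control it by a moving frame and by a Casimir functional concentrated at the equator. This proves Theorem \ref{T:Mean}.

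For Theorem \ref{T:Exp} we must also prevent the zonal part, which does not decay, from feeding the nonzonal part. We compare the solution with a zonal solution of the heat equation by an energy-Casimir functional. The vorticity is not monotone in $z$, so each hemisphere needs its own Casimir. The flux between the hemispheres is the source of the restriction on $\eps$ in part (1), and it vanishes for dihedral data.

For Theorem \ref{T:Low} we modify $\Omega$ in polar caps of radius $\eps^{1/3}$ so that the rotation there is almost rigid. The modified flow traps a Rossby wave, which is close to a conformal image of a sectoral harmonic.

\subsection{Literature overview}
The nonlinear stability of the two-jet flow on the viscous time scale was studied in \cite{STY,Miu22}. The results on enhanced dissipation in \cite{Miu21,MaeMiu} are linear, and we know of no earlier nonlinear result of this kind on the sphere. For the Euler equations, the stability of flows of degree two was studied in \cite{ConGer,CWZ,DelMel}.

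For the Kolmogorov flow on a flat torus, the linear rate $\sqrt\nu$ predicted by Beck and Wayne \cite{BecWay} was proved in \cite{IMM,WeiZha,WZZ}. Lin and Xu \cite{LinXu} proved nonlinear enhanced dissipation, without a rate, for $L^2$ perturbations of size $O(\nu)$. On nonsquare tori, Wei, Zhang, and Zhao \cite{WZZ} allowed the size $\nu^{2/3+}$, and Chen, Jia, Wei, and Zhang \cite{CJWZ} reached $\nu^{1/3}$ for perturbations in $H^3$. The latter exponent concerns a stronger norm than ours. The analogue of our problem is the square torus, where the linearized operator also has a nonshear kernel. It is included in \cite{LinXu}, while Coti Zelati, Elgindi, and Widmayer \cite{CEW} showed that the linear estimate does not carry over unchanged to the nonlinear problem there. Near the Couette flow, enhanced dissipation for perturbations of size independent of $\nu$ is known in Gevrey classes \cite{BMV}. The threshold at low regularity was studied in \cite{MasZha,LMZ}.

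Several of our tools have earlier sources. The splitting into mixed low modes and dissipated high modes is that of \cite{CKRZ,LinXu}. The identity \eqref{E:Turan} is of a type classical in the theory of orthogonal polynomials \cite{DomNev}, and we weight it as in the energy method for limiting absorption \cite{Dat}. The passage from resolvent bounds to observability follows \cite{BurZwo}. Casimirs were used to control a degenerate eigenspace in \cite{WirShe,ConGer,CWZ}. Section \ref{S:Exp} adapts the method of Arnold \cite{Arn}, which was applied to viscous vortices in \cite{GalSve}.

\subsection{Organization of this paper}
Section \ref{S:Pre} collects notation and elementary inequalities. Bounds uniform in $\nu$ are derived in Section \ref{S:Stab}, and the linear space-time estimate in Section \ref{S:Lin}. Theorems \ref{T:Mean}, \ref{T:Exp}, and \ref{T:Low} are proved in Sections \ref{S:Mean}, \ref{S:Exp}, and \ref{S:Low}, respectively.

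\section{Preliminaries} \label{S:Pre}
We write $X\lesssim Y$ if $X\le CY$ with an absolute constant $C$, and $X\simeq Y$ if also $Y\lesssim X$. The amplitude $\eps$ is always assumed small enough. The inner product of $L^2(S^2)$ is $(\cdot,\cdot)$. For real $f$, the operator $\{f,\cdot\}$ is skew-symmetric, and $|\{f,g\}|\le|\nabla f||\nabla g|$.

Let $Y_n^m$ be the orthonormal spherical harmonics, so that $-\Delta Y_n^m=\lambda_nY_n^m$ with $\lambda_n=n(n+1)$. They satisfy (see \cite[Section 2]{Miu21})
\begin{align} \label{E:Rec}
zY_n^m=a_n^mY_{n-1}^m+a_{n+1}^mY_{n+1}^m,\qquad a_n^m=\sqrt{\frac{n^2-m^2}{4n^2-1}}.
\end{align}
We denote by $\cP_m$ the projection onto the longitudinal wavenumber $m$, and put $g_{>L}=\sum_{|m|>L}\cP_mg$ and $g_{\le L}=g-g_{>L}$. The range of $\Q$ is denoted by $\cY$. On the range of $\Pi_{\ge3}$ we have
\begin{align} \label{E:Coer}
\tfrac12\le B\le1,\qquad (-Ag,Bg)\simeq\|\nabla g\|^2.
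\end{align}
For $K\ge1$ and $g$ with zero mean we set
\begin{align*}
\|g\|_K^2=\sum_{n\ge1}(1+K/n)^{1/2}\|\Pi_ng\|^2.
\end{align*}

\begin{lemma} \label{L:Basic}
Let $K,L\ge1$ and let $g$ have zero mean. Then
\begin{gather}
\|\nabla\Pi_{\le K}g\|_{L^\infty}\lesssim K^2\|g\|,\qquad \|\nabla\Delta^{-1}\Pi_{>K}g\|_{L^\infty}\lesssim K^{-1}\|\nabla g\|, \label{E:Bern}\\
\|\nabla\Delta^{-1}\Pi_{\le K}g\|_{L^\infty}\lesssim\min\{\|g\|_K,\ \|g\|\log 2K\},\qquad \|\nabla\Delta^{-1}\cP_0g\|_{L^\infty}\lesssim\|g\|, \label{E:Vel}\\
\int_{\{|z|\le1/2\}}|g_{\le L}|^6\lesssim L^2\|g\|^4\|\nabla g\|^2. \label{E:L6}
\end{gather}
If $g$ is a polynomial in $z$ of degree at most $2K$, then
\begin{align} \label{E:Poly}
|\partial_z^jg|\lesssim K^{j+1/2}(\sin\theta+K^{-1})^{-j-1/2}\|g\|,\qquad 0\le j\le3.
\end{align}
\end{lemma}

\begin{proof}
The addition theorem gives $\sum_m|\nabla Y_n^m|^2=\lambda_n(2n+1)/4\pi$, so $\|\nabla\Pi_ng\|_{L^\infty}\lesssim n^{3/2}\|\Pi_ng\|$. Summing by the Cauchy--Schwarz inequality, we get \eqref{E:Bern} and the first part of \eqref{E:Vel}. For zonal $g$ we have $|\nabla\Delta^{-1}g|=|\int_z^{\pm1}g\,dz'|/\sin\theta$ with either sign, which gives the second part.

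Let $N(z)$ be the $L^2$-norm of $g$ in $\varphi$. Then $|g_{\le L}|^2\lesssim LN(z)^2$, and $N(z)^2\lesssim\|g\|\|\nabla g\|$ for $|z|\le1/2$. The integral in \eqref{E:L6} is at most $CL^2\int_{-1/2}^{1/2}N^6\,dz$, and \eqref{E:L6} follows.

Finally, the Legendre polynomials satisfy $|P_n^{(j)}(\cos\theta)|\lesssim n^{j-1/2}(\sin\theta+n^{-1})^{-j-1/2}$ by \cite[Theorem 7.32.2]{Sze}. This and the Cauchy--Schwarz inequality give \eqref{E:Poly}.
\end{proof}

\section{Uniform stability of the two-jet Kolmogorov type flow} \label{S:Stab}
Here we introduce the moving frame and derive bounds that are uniform in $\nu$.

Write $\zeta=H+w$ with $H=\Pi_2\zeta$ and $w=\Pi_{\ge3}\zeta$. Since $\Delta H=-6H$, we have $B\zeta=Bw$ and
\begin{align} \label{E:Split}
\{\Delta^{-1}\zeta,\zeta\}=-\tfrac16\{H,Bw\}+\{\Delta^{-1}w,w\}.
\end{align}
The left-hand side is orthogonal to $\zeta$ and to $\Delta^{-1}\zeta$. Hence $\frac{d}{dt}(w,Bw)=2\nu(Aw,Bw)$, and \eqref{E:Coer} gives
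\begin{align} \label{E:En}
\sup_{t\ge0}\|w(t)\|^2+\nu\int_0^\infty\|\nabla w\|^2\,dt\lesssim\eps^2.
\end{align}

The function $H$ is of class $C^1$ in $t$. As long as its largest eigenvalue is simple, we define $R(t)\in SO(3)$ by $\dot Rx=(\be\times\dot\be)\times Rx$, starting from a rotation $R(0)=I+O(\eps)$ with $R(0)\be_3=\be(0)$. Then $R(t)\be_3=\be(t)$. \emph{Until the end of Section \ref{S:Exp} we replace $\zeta(t,x)$ by $\zeta(t,R(t)x)$.} This turns $\Q_t$ into $\Q$ and does not affect \eqref{E:Split} or \eqref{E:En}. The equation becomes
\begin{align} \label{E:Frame}
\partial_t\zeta+\cN=\nu A\zeta+4\nu\sigma_*\Omega+\nu f,\qquad \cN=\{\Psi,\zeta\},\quad \Psi=\Delta^{-1}\zeta+\ell.
\end{align}
Here $\ell(t)\in\mathrm{span}\{x_1,x_2\}$, $\sigma_*(t)=\sigma P_2(\be(t)\cdot\be_3)$, and $f(t)=4\sigma(I-\cP_0)(\Omega\circ R(t))\in E_2$. The operator $\{\ell,\cdot\}$ commutes with $\Delta$, so
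\begin{align} \label{E:Orth}
(\cN,1)=(\cN,\zeta)=(\cN,Bw)=0.
\end{align}

If $\sigma=0$, then $f=0$. If $\omega_0$ is invariant under a nontrivial rotation about $\be_3$, then $\be(t)=\be_3$, we take $R=I$, and $f=\ell=0$. In the case \eqref{E:tstar}, the original $H$ satisfies $\|H(t)-\Omega\|\lesssim\eps(1+t)$ on $[0,t_*]$ by \eqref{E:NS}, \eqref{E:Split}, and \eqref{E:En}. Hence $|\be-\be_3|+\|f\|\lesssim\eps t_*\le\eps^{1/10}$. In all cases we have, on $[0,t_*]$,
\begin{align} \label{E:f}
0\le\sigma_*\le1,\qquad \nu\|f\|\lesssim\nu^{1/2}\eps^{9/10},\qquad \nu\int_0^t\|f\|\,ds\lesssim\eps^{4/5}.
\end{align}
Let $a(t)\in[e^{-4},1]$ solve $\dot a=4\nu(\sigma_*-a)$ with $a(0)=1$. We set
\begin{align*}
\omega=\zeta-a\Omega=h+w,\qquad h=H-a\Omega,\qquad u=\Q\zeta=w-\cP_0w.
\end{align*}
Then $\|\omega(0)\|\lesssim\eps$ and
\begin{align} \label{E:om}
\partial_t\omega+\cN=\nu A\omega+\nu f.
\end{align}
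By the choice of the frame, $h$ lies in $\mathrm{span}\{Y_2^0,Y_2^{\pm2}\}$. Therefore
\begin{align} \label{E:gradh}
|\nabla h|\lesssim\|h\|\sin\theta.
\end{align}
If $\omega_0$ is dihedral, then $h$ is zonal and $\cP_0\omega$ is even in $z$.

\begin{lemma} \label{L:Shape}
The largest eigenvalue of $H$ is simple on $[0,t_*]$, and on this interval
\begin{align*}
\|\cP_0h\|\lesssim\eps,\qquad \|h(t)\|\lesssim\beta(t):=\eps^{4/5}+\eps^{4/7}(\nu t)^{2/7},\qquad \|\ell\|\lesssim\|u\|+\nu\|f\|.
\end{align*}
\end{lemma}

\begin{proof}
By continuity it suffices to prove the estimates on an interval $[0,t]$ where the frame exists and $b=\sup_{[0,t]}\|h\|$ is below a small absolute constant.

Let $y=(\omega,\Omega)+\|\omega\|^2/2a$. Testing \eqref{E:om} with $\zeta/a$ and using \eqref{E:Orth}, we get
\begin{align*}
|\dot y+4\nu y|\lesssim\nu\|\nabla\omega\|^2+\nu\|f\|\|\omega\|.
\end{align*}
By \eqref{E:En} and \eqref{E:f}, it follows that
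\begin{align} \label{E:h0}
\|\cP_0h\|\lesssim\eps+b^2\quad\text{on}\quad[0,t].
\end{align}
So the first two estimates follow from $b\lesssim\beta(t)$. Since $\beta$ is increasing, we may assume that $b=\|h(t)\|$. We may also assume that $b$ exceeds a large multiple of $\eps^{4/5}$, so that $\eps^2b^{-2}$ is much smaller than $b^{1/2}$.

Fix a smooth nonincreasing function $\Phi$, positive on $(-\infty,0)$ and zero on $[0,\infty)$, with $\Phi'$ and $\Phi''$ bounded. Put
\begin{align*}
q=\frac{\zeta+a}{3a}=z^2+\frac{\omega}{3a},\qquad \mathcal{C}=\int_{S^2}\Phi(q/b).
\end{align*}
Since $q(0)\ge\omega(0)/3$, we have $\mathcal C(0)\lesssim\eps^2b^{-2}$. By \eqref{E:h0}, $h(t)$ equals $b'\sin^2\theta\cos(2\varphi-\varphi_0)$ with $b'\simeq b$, up to an error much smaller than $b$. Thus $z^2+h(t)/3a\le-cb$ on a set of measure at least $cb^{1/2}$. For fixed $c'>0$, the set where $|w|\ge c'b$ has measure $O(\eps^2b^{-2})$. Hence $\mathcal C(t)\gtrsim b^{1/2}$.

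Next, \eqref{E:om} and $(\Delta+6)h=0$ give
\begin{align*}
\dot{\mathcal C}=\frac{\nu}{3ab}\int_{S^2}\Phi'(q/b)\left((\Delta+6)w+f-\frac{4\sigma_*}{a}\omega\right).
\end{align*}
The integrand vanishes outside $\Sigma=\{q<0\}$. On $\Sigma$ we have $\omega<0$, so the last term contributes a nonpositive amount. We also have $z^2\lesssim b+|w|$ on $\Sigma$. This yields $|\Sigma|\lesssim b^{1/2}$ and $\|z\|_{L^2(\Sigma)}^2\lesssim b^{3/2}+b^{1/4}\eps\lesssim b^{3/2}$, and therefore $\|\nabla q\|_{L^2(\Sigma)}\lesssim b^{3/4}+\|\nabla w\|$. After an integration by parts,
\begin{align*}
\dot{\mathcal C}\lesssim\nu\bigl(b^{-5/4}\|\nabla w\|+b^{-2}\|\nabla w\|^2+b^{-1/2}\|f\|\bigr).
\end{align*}
We integrate in time and use \eqref{E:En} and \eqref{E:f} to get
\begin{align*}
b^{1/2}\lesssim\eps^2b^{-2}+\eps(\nu t)^{1/2}b^{-5/4}+\eps^{4/5}b^{-1/2}.
\end{align*}
This means that $b\lesssim\beta(t)$.

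Finally, we project \eqref{E:Frame} onto $\mathrm{span}\{Y_2^{\pm1}\}$. Only $\cN$ and $\nu f$ contribute. The projection of $\{\ell,\zeta\}$ is that of $\{\ell,a\Omega+h\}$, and its norm is comparable to $\|\ell\|$. The projection of $\{\Delta^{-1}\zeta,\zeta\}$ is $O(\|u\|)$, because $\zeta-u$ contains only even wavenumbers $m$. This gives the bound for $\ell$.
\end{proof}

\section{Space-time estimate for the perturbation operator} \label{S:Lin}
In this section we analyze the bounded self-adjoint operator $J=B^{1/2}\Q zB^{1/2}$ on $\cY$. Since $\|Jv\|\le\|zB^{1/2}v\|$, we have
\begin{align} \label{E:J}
\bigl((I-J^2)v,v\bigr)\ge6\|(-\Delta)^{-1/2}v\|^2+\|\sin\theta\,B^{1/2}v\|^2,\qquad v\in\cY.
\end{align}

Fix $m\ne0$ and let $n_0=\max\{3,|m|\}$. We identify $v=\sum_{n\ge n_0}v_nY_n^m\in\cP_m\cY$ with its sequence of coefficients, and set $v_{n_0-1}=0$. By \eqref{E:Rec}, $(Jv)_n=\alpha_{n+1}v_{n+1}+\alpha_nv_{n-1}$, where $\alpha_n\ge0$ and
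\begin{align*}
4\alpha_n^2=(1-b_n)\left(1-\frac6{\lambda_n}\right)\left(1-\frac6{\lambda_{n-1}}\right),\qquad b_n=\frac{4m^2-1}{4n^2-1}.
\end{align*}
In particular $\alpha_{n_0}=0$. Put $V_n=1-4\alpha_n^2$. The three factors above are nonnegative and increasing for $n\ge n_0$, so $V_n-V_{n+1}\ge(b_n-b_{n+1})/4\ge b_n/3n$. Also $b_n\le V_n\le25b_n$, because $6/\lambda_{n-1}\le12b_n$. Hence
\begin{align} \label{E:Mono}
V_n-V_{n+1}\ge\frac{V_n}{75n},\qquad V_n\ge\frac{3}{4n^2},\qquad n\ge n_0.
\end{align}

\begin{lemma} \label{L:LAP}
Let $\gamma=1/100$ and $\mu\in[-1,1]$. If $v$ is a finitely supported sequence and $g=(J-\mu)v$, then
\begin{align*}
\sum_nn^{\gamma-1}(1-\mu^2+n^{-2})|v_n|^2\lesssim\sum_nn^{\gamma+1}|g_n|^2.
\end{align*}
\end{lemma}

\begin{proof}
Let $p_n=2\alpha_{n+1}v_{n+1}-\mu v_n$ and
\begin{align*}
S_n&=4\alpha_{n+1}^2(|v_n|^2+|v_{n+1}|^2)-4\mu\alpha_{n+1}\mathrm{Re}(v_n\bar v_{n+1})\\
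&=|p_n|^2+(1-\mu^2-V_{n+1})|v_n|^2.
\end{align*}
We multiply the equation $g_n=\alpha_{n+1}v_{n+1}+\alpha_nv_{n-1}-\mu v_n$ by the conjugate of $p_n-g_n=\alpha_{n+1}v_{n+1}-\alpha_nv_{n-1}$ and take the real part. This gives
\begin{align} \label{E:Turan}
S_n-S_{n-1}=(V_n-V_{n+1})|v_n|^2+4\,\mathrm{Re}\bigl(g_n(\bar p_n-\bar g_n)\bigr),\qquad S_{n_0-1}=0.
\end{align}
Multiplying by $n^\gamma$ and summing by parts, we find
\begin{align*}
\sum_n\bigl((n+1)^\gamma-n^\gamma\bigr)S_n+\sum_nn^\gamma(V_n-V_{n+1})|v_n|^2\le4\sum_nn^\gamma|g_n|(|p_n|+|g_n|).
\end{align*}
The difference $(n+1)^\gamma-n^\gamma$ lies between $\gamma n^{\gamma-1}/2$ and $\gamma n^{\gamma-1}$. By \eqref{E:Mono} and $\gamma<1/75$, the left-hand side is therefore at least $c\sum_nn^{\gamma-1}\{|p_n|^2+(1-\mu^2+n^{-2})|v_n|^2\}$. Young's inequality completes the proof.
\end{proof}

\begin{lemma} \label{L:Res}
Let $K\ge1$ and $\mu\in\mathbb R$. Suppose that $v,g\in\cP_m\cY$ and $G\in\cP_mL^2(S^2)$ satisfy $(J-\mu)v=g+B^{1/2}\Q(\sin\theta\,G)$. Then
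\begin{align*}
\|v\|_K^2\lesssim\|v\|^2+K^4\|\Pi_{\le6K}g\|^2+K^2\|G\|^2.
\end{align*}
\end{lemma}

\begin{proof}
Let $s>0$ be given by $s^2=(1-\mu^2)_++K^{-2}$. We first assume $G=0$ and prove
\begin{align} \label{E:Res0}
\|v\|_K^2\lesssim\|v\|^2+K^2s^{-2}\|\Pi_{\le6K}g\|^2.
\end{align}
Take a smooth cutoff $\chi$ equal to one on $[0,1]$ and to zero on $[2,\infty)$. Put $\chi_n=\chi(n/K)$, $\tilde\chi_n=\chi(n/3K)$, and $y_n=\tilde\chi_nv_n$. A direct computation gives
\begin{align*}
\bigl((J-\mu)y,y\bigr)=\mathrm{Re}(g,\tilde\chi^2v)-\sum_n\alpha_{n+1}(\tilde\chi_{n+1}-\tilde\chi_n)^2\mathrm{Re}(v_n\bar v_{n+1}),
\end{align*}
and so
\begin{align} \label{E:IMS}
\bigl|\bigl((J-\mu)y,y\bigr)\bigr|\lesssim s^2\|v\|^2+s^{-2}\|\Pi_{\le6K}g\|^2.
\end{align}

\textbf{Case 1:} $|\mu|\ge1$. Here $s=K^{-1}$ and $|\mu|\pm J\ge(I-J^2)/2$. By \eqref{E:J}, the left-hand side of \eqref{E:IMS} controls $\sum_{n\le K}n^{-2}|v_n|^2$. This gives \eqref{E:Res0}.

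\textbf{Case 2:} $|\mu|<1$. Let $(Dv)_n=\alpha_{n+1}v_{n+1}-\alpha_nv_{n-1}$. Since $\alpha_n\le1/2$, the parallelogram law gives $\|Dy\|^2+\|Jy\|^2\le\|y\|^2$. Thus, by \eqref{E:IMS},
\begin{align*}
\sum_{n\le2K}|(Dv)_n|^2\le(1-\mu^2)\|y\|^2-2\mu\bigl((J-\mu)y,y\bigr)\lesssim s^2\|v\|^2+s^{-2}\|\Pi_{\le6K}g\|^2.
\end{align*}
The $n$-th term of $(J-\mu)(\chi_nv_n)$ is
\begin{align*}
\chi_ng_n+(\chi_{n+1}-\chi_n)(Dv)_n+\alpha_n(\chi_{n+1}-2\chi_n+\chi_{n-1})v_{n-1}.
\end{align*}
This sequence is supported in $n\le3K$. Since $sK\ge1$, its squared norm is at most a constant times $\|\Pi_{\le6K}g\|^2+s^2K^{-2}\|v\|^2$. Lemma \ref{L:LAP} now yields
\begin{align*}
s^2\sum_{n\le K}(K/n)^{1-\gamma}|v_n|^2\lesssim K^2\|\Pi_{\le6K}g\|^2+s^2\|v\|^2,
\end{align*}
and \eqref{E:Res0} follows.

For general $G$, set $v'=(J-\mu-is^2)^{-1}B^{1/2}\Q(\sin\theta\,G)$. By \eqref{E:J} and duality, every continuous function $\Phi$ on $[-1,1]$ satisfies
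\begin{align*}
\|\Phi(J)B^{1/2}\Q(\sin\theta\,G)\|\le\|G\|\sup_{|x|\le1}\sqrt{1-x^2}\,|\Phi(x)|.
\end{align*}
Since $1-x^2\le s^2+2|x-\mu|$ for $|x|\le1$, we get $s\|v'\|+\|(I-J^2)^{1/2}v'\|\lesssim\|G\|$. Using \eqref{E:J} once more, we obtain $\|v'\|_K\lesssim K\|G\|$. It remains to apply \eqref{E:Res0} to $(J-\mu)(v-v')=g-is^2v'$.
\end{proof}

\begin{theorem} \label{T:Obs}
Let $K,L\ge1$ and let $a\colon[t_0,t_1]\to[e^{-4},1]$ be continuous. Suppose that $u\in C([t_0,t_1];\cY)\cap L^2(t_0,t_1;H^1)$ satisfies $\cP_mu=0$ for $|m|<L$ and
\begin{align} \label{E:Lin}
\partial_tu+a\Q z\partial_\varphi Bu=\Q(F+\sin\theta\,G),
\end{align}
where $F\in L^2(t_0,t_1;H^{-1})$ and $G\in L^2(t_0,t_1;L^2)$. Then
\begin{align*}
\int_{t_0}^{t_1}\|u\|_K^2\,dt\lesssim\frac{K^2}L\sum_{j=0,1}\|u(t_j)\|^2+\int_{t_0}^{t_1}\left(\frac{\|\nabla u\|^2}{K^2}+\frac{K^4}{L^2}\|\Pi_{\le6K}F\|^2+\frac{K^2}{L^2}\|G\|^2\right)dt.
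\end{align*}
\end{theorem}

\begin{proof}
By a change of the time variable we may assume $a=1$. For $|m|\ge L$, the function $v=B^{1/2}\cP_mu$ solves
\begin{align*}
\partial_tv+imJv=B^{1/2}\Q\cP_m(F+\sin\theta\,G).
\end{align*}
We extend it to $t<t_0$ and to $t>t_1$ by $e^{-L|t-t_j|/K^2}e^{-im(t-t_j)J}v(t_j)$, with $j=0$ and $j=1$ respectively. Each extension has squared $L^2$-norm $K^2\|v(t_j)\|^2/2L$ and solves the same equation with right-hand side $\pm LK^{-2}v$.

Now we take the Fourier transform in time, divide by $im$, and apply Lemma \ref{L:Res} at almost every frequency. Plancherel's theorem and summation in $m$ give the asserted inequality with $\|u\|^2$ in place of $K^{-2}\|\nabla u\|^2$. To finish, we use
\begin{align*}
\|u\|^2\le\eta^{1/2}\|u\|_K^2+(\eta K)^{-2}\|\nabla u\|^2
\end{align*}
with a small absolute constant $\eta>0$ and absorb the first term.
\end{proof}

\section{Enhanced dissipation in time average} \label{S:Mean}
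We return to the nonlinear problem, with the notation of Section \ref{S:Stab}.

\begin{lemma} \label{L:NL}
There is an absolute constant $c_0\in(0,1)$ such that, if $1\le K\le\min\{\nu^{-1/4},c_0\eps^{-1/3}\}$ and $[t_0,t_1]\subset[0,t_*]$, then
\begin{align} \label{E:NL}
\int_{t_0}^{t_1}\|u\|_K^2\,dt\lesssim K^2\sum_{j=0,1}\|u(t_j)\|^2+K^{-2}\int_{t_0}^{t_1}\|\nabla u\|^2\,dt+\frac{K^2\beta(t_1)^2\eps^2}{\nu}.
\end{align}
The last term can be omitted if $\omega_0$ is dihedral. Moreover, if $K^2\beta(t_1)\le1$, then
\begin{align} \label{E:High}
\int_0^{t_1}\|u\|_K^2\,dt\lesssim\frac{\eps^2}{\nu K^2},\qquad \int_0^{t_1}\|u_{>L}\|^2\,dt\lesssim L^{-2/5}\frac{\eps^2}{\nu K^2},\qquad L\ge1.
\end{align}
\end{lemma}

\begin{proof}
By \eqref{E:Split} and \eqref{E:Frame}, $u$ satisfies \eqref{E:Lin} with
\begin{align*}
F=\nu Au-\{\ell,w\}-\{\Delta^{-1}\cP_0w,u\}-\{\Delta^{-1}u,w\},\qquad \sin\theta\,G=\tfrac16\{h,Bw\}.
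\end{align*}
From \eqref{E:gradh} and Lemma \ref{L:Shape} we get $\|G\|\lesssim\beta(t_1)\|\nabla w\|$. For $N\ge1$, duality and \eqref{E:Bern} give
\begin{align*}
\|\Pi_{\le6N}\{\psi,g\}\|\lesssim\min\{N\|\nabla\psi\|_{L^\infty},\,N^2\|\nabla\psi\|\}\,\|g\|.
\end{align*}
We use the second bound for $\psi=\Delta^{-1}\Pi_{>N}u$. For $\psi=\Delta^{-1}\Pi_{\le N}u$ and $\psi=\Delta^{-1}\cP_0w$ we use the first bound and \eqref{E:Vel}. We also have $\|\Pi_{\le6N}\{\ell,w\}\|\lesssim\|\ell\|\min\{N\eps,\|\nabla w\|\}$. Together with \eqref{E:En} and Lemma \ref{L:Shape}, these bounds yield
\begin{align} \label{E:F}
\|\Pi_{\le6N}F\|\lesssim\nu N\|\nabla u\|+\eps N\|u\|_N+\nu\|f\|\|\nabla w\|.
\end{align}

We apply Theorem \ref{T:Obs} with $L=1$ and insert \eqref{E:F} with $N=K$. We have $\nu^2K^6\le K^{-2}$, and $K^4\nu^2\|f\|^2\lesssim\eps^{9/5}\le\beta(t_1)^2$ by \eqref{E:f}. The term $\eps^2K^6\|u\|_K^2$ is absorbed if $c_0$ is small. This proves \eqref{E:NL}. In the dihedral case $f=0$ and $h$ is zonal, so $\|G\|\lesssim\eps\|\nabla u\|$. Since $K^2\eps^2\le K^{-2}$, the last term of \eqref{E:NL} is then not needed.

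The first part of \eqref{E:High} follows from \eqref{E:NL}, \eqref{E:En}, and $K^2\le(\nu K^2)^{-1}$. For the second part we apply Theorem \ref{T:Obs} to $u_{>L}$, with $N=KL^{1/5}$ in place of $K$. The endpoint term and the gradient term gain the factors $L^{-3/5}$ and $L^{-2/5}$ over the bounds just used. By \eqref{E:F} and $\|u\|_N^2\le L^{1/10}\|u\|_K^2$, each of the other terms gains at least $L^{-2+6/5+1/10}=L^{-7/10}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Mean}]
We use \eqref{E:High} with $K=\min\{\nu^{-1/4},c_0\eps^{-1/3},\beta(t)^{-1/2}\}\ge1$ to get
\begin{align*}
\int_0^t\|u\|^2\,ds\lesssim\bigl(T+\nu^{-1}\beta(t)\bigr)\eps^2.
\end{align*}
Since $\eps^{4/7}(\nu t)^{2/7}=(\eps^{2/3})^{5/7}(\eps^{1/3}\nu t)^{2/7}$, Young's inequality gives $\beta(t)\lesssim\eps^{2/3}+\eps^{1/3}\nu t$. The theorem follows.
\end{proof}

\section{Exponential decay of the nonzonal part} \label{S:Exp}
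The main task of this section is to show that a solution which is close to a smooth zonal flow at one time remains so for a time of order $(\nu K^2)^{-1}$.

Let $\kappa=10^{-3}$. For $K\ge1$ we put $\cS=\cP_0\Pi_{\le2K}$ and $\tilde w=(I-\cS)w$. On an interval $[t_0,t_1]\subset[0,t_*]$ we consider two cases, each with its own remainder $r_\eps$:
\begin{itemize}
\item[(G)] $\nu\ge\eps^{4/3+\kappa}$ and $\nu K^2t_1\le\eps^{-\kappa}$. Here $r_\eps=\eps^{2+\kappa/4}$.
\item[(D)] $\omega_0$ is dihedral. Here $r_\eps=0$.
\end{itemize}

\begin{lemma} \label{L:Arnold}
For each $M\ge1$ there are $c_M\in(0,c_0]$ and $\eps_M>0$ with the following property. Suppose that \textup{(G)} or \textup{(D)} holds and that
\begin{align*}
\eps\le\eps_M,\qquad 1\le K\le\min\{\nu^{-1/4},c_M\eps^{-1/3}\},\qquad \nu K^2(t_1-t_0)\le M.
\end{align*}
Then, with an implied constant independent of $M$,
\begin{align*}
\sup_{[t_0,t_1]}\|\tilde w\|^2+\nu\int_{t_0}^{t_1}\|\nabla\tilde w\|^2\,dt\lesssim\|\tilde w(t_0)\|^2+r_\eps.
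\end{align*}
\end{lemma}

\begin{proof}
All time integrals and suprema in this proof are over $[t_0,t_1]$.

\textbf{Step 1:} the reference flow. We define
\begin{gather*}
W(t)=e^{\nu(t-t_0)A}\cS\omega(t_0),\qquad Z=a\Omega+W,\qquad g=BW,\\
p=\zeta-Z=k+v,\qquad k=\Pi_2p,\qquad v=\Pi_{\ge3}p.
\end{gather*}
Then $\partial_tp+\cN=\nu Ap+\nu f$ and $Bw=Bv+g$. Since $\tilde w=(I-\cS)v$ and $v(t_0)=\tilde w(t_0)$, it suffices to estimate
\begin{align*}
X^2=\sup\|v\|^2+\nu\int\|\nabla v\|^2\,dt.
\end{align*}
By \eqref{E:En} and Lemma \ref{L:Shape},
\begin{align} \label{E:Crude}
X^2+\sup\bigl(\|W\|^2+\|\cP_0p\|^2\bigr)+\nu\int\bigl(\|\nabla W\|^2+M^{-1}\|\nabla\cP_0p\|^2\bigr)\,dt\lesssim\eps^2.
\end{align}
Let $\Theta=\sin\theta+K^{-1}$. From \eqref{E:Poly} we get, for $\phi=W,g$ and $0\le j\le3$,
\begin{align} \label{E:W}
|\partial_z^j\phi|+(\nu K^2)^{-1}|\partial_t\partial_z^j\phi|\lesssim\eps K^{j+1/2}\Theta^{-j-1/2}.
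\end{align}
In particular $|\partial_zW|\lesssim\eps K^3\le c_M^3$ and $|\partial_tZ|\lesssim\nu$.

\textbf{Step 2:} the Casimirs. In the case (G) we set
\begin{gather*}
\rho=\eps^\kappa K^{-1},\qquad \beta=\eps^{4/7-\kappa}K^{-4/7},\qquad \delta_1=\eps K^{3/2}\rho^{-1},\qquad \delta=\eps K^3+\eps^{-2\kappa}\delta_1,\\
\cE(z)=\eps K^{3/2}\left(\Theta^{-3/2}+\frac{\eps^{-2\kappa}}{|z|+\rho}\right)\le\delta.
\end{gather*}
Since $K\le\eps^{-1/3}$ and $\|\cE\|_{L^1}\lesssim\eps^{1-3\kappa}K^{3/2}$, we have
\begin{align} \label{E:Par}
\eps^{16/21}\le\beta\le\eps^{2/21-3\kappa}\rho^2,\qquad \delta_1\le\eps^{1/6-\kappa},\qquad \beta^2\|\cE\|_{L^1}\lesssim\eps^{2+1/42-5\kappa}.
\end{align}
Moreover $\beta(t_1)\lesssim\beta$ by (G), so $|k|+|\nabla k|\lesssim\beta$.

For $|z|\le1/2$ we have $|\partial_zW|\lesssim\delta_1\rho$. Hence
\begin{align} \label{E:Zmono}
\partial_zZ/z\simeq1\quad\text{for }|z|\ge\rho/2,\qquad Z(\pm\rho)-Z(z)\gtrsim\rho^2\quad\text{for }|z|\le\rho/2.
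\end{align}
Take a smooth function $\eta$ equal to zero on $[-1,1]$ and to one outside $[-2,2]$. We write
\begin{align*}
g-g|_{z=0}=g^\sharp+g^\flat,\qquad g^\sharp=\eta(z/\rho)(g-g|_{z=0}),\qquad \Gamma=\partial_zg^\sharp/\partial_zZ.
\end{align*}
By \eqref{E:W} and \eqref{E:Zmono},
\begin{alignat}{2}
|\Gamma|+\rho|\partial_z\Gamma|+(\nu K^2)^{-1}|\partial_t\Gamma|&\lesssim\eps K^{3/2}|z|^{-1},&\qquad&\rho\le|z|\le1/2, \label{E:Gam1}\\
|\Gamma|+K^{-1}\Theta|\partial_z\Gamma|+(\nu K^2)^{-1}|\partial_t\Gamma|&\lesssim\eps K^{3/2}\Theta^{-3/2},&&|z|\ge1/2. \label{E:Gam2}
\end{alignat}
We define functions $F_\pm(t,\xi)$, with primes denoting $\partial_\xi$, by $F_\pm=F_\pm'=0$ for $\xi\le Z(\pm\rho)$ and
\begin{align} \label{E:DefF}
\begin{alignedat}{2}
F_\pm''(Z(z))&=\Gamma(z),&\qquad&\rho\le\pm z\le1,\\
F_\pm''(Z(\pm1)+\xi)&=\Gamma(\pm1)(1-K^2\xi)_+,&&\xi\ge0.
\end{alignedat}
\end{align}
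Let $\chi_+(z)+\chi_-(z)=1$ be a smooth partition of unity with $\chi_\pm=1$ for $\pm z\ge\rho/2$ and $|\chi_\pm'|\lesssim\rho^{-1}$. Then $F_\pm'(Z)=g^\sharp$ on the support of $\chi_\pm$.

In the case (D) we set $\rho=K^{-1}$, $\cE=\delta=\eps K^3$, $g^\sharp=g$, $g^\flat=0$, and $\chi_\pm=1/2$. Now $\phi=W,g$ are even, so $\partial_z\phi/z=\int_0^1(\partial_z^2\phi)(\tau z)\,d\tau$ and $\partial_z^3\phi$ is odd. We also use \eqref{E:W} for $j=4$, which holds by the same proof. Hence $\partial_zZ/z\simeq1$ on $[-1,1]$. The function $\Gamma=\partial_zg/\partial_zZ$ satisfies \eqref{E:Gam2} and
\begin{align*}
|\Gamma|+(\nu K^2)^{-1}|\partial_t\Gamma|\lesssim\eps K^{5/2},\qquad |\partial_z\Gamma|\lesssim\eps K^{7/2}\min\{1,K|z|\},\qquad |z|\le1/2.
\end{align*}
We choose a single function $F_+=F_-$ with $F_\pm'(Z)=g$, and extend $F_\pm''$ beyond both ends of the range of $Z$ as in the second line of \eqref{E:DefF}.

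\textbf{Step 3:} pointwise bounds. In both cases $F''=F_\pm''$ is Lipschitz continuous in $(t,\xi)$. Put $D(z)=(|z|+\rho)\Theta$, so that $D\gtrsim\rho$ and $|\nabla Z|\lesssim D$. At $\xi=Z(z)$ we have $F'''=\partial_z\Gamma/\partial_zZ$ and $\partial_tF''=\partial_t\Gamma-F'''\partial_tZ$. The bounds for $\Gamma$ therefore give
\begin{align} \label{E:Fb}
|F''|+(K^{-2}+K^{-1}D(z))|F'''|+(\nu K^2)^{-1}|\partial_tF''|\lesssim\cE(z).
\end{align}
On each extension, the same bound holds with $z$ the corresponding endpoint.

Call a point \emph{good} if $|p|\le c_1D^2$ there, where $c_1$ is a small absolute constant, and \emph{bad} otherwise. Set $\mu=\cE$ at good points and $\mu=\delta$ at bad points. We claim that on the support of $\chi_\pm$, for $\xi$ between $Z$ and $\zeta$,
\begin{align} \label{E:mu}
\begin{gathered}
|F''(\xi)|+K^{-2}|F'''(\xi)|+(\nu K^2)^{-1}|\partial_tF''(\xi)|\lesssim\mu,\\
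|F''(\zeta)-F''(Z)||\nabla Z|\lesssim K\mu|p|.
\end{gathered}
\end{align}
At a good point, either $F$ vanishes near $\xi$, or \eqref{E:Fb} applies to $\xi$ with some $z'$ satisfying $|z'^2-\bar z^2|\lesssim c_1D(z)^2$. Here $\bar z=\max\{|z|,\rho\}$ in the case (G) and $\bar z=z$ in the case (D). Then $D(z')\simeq D(z)$ and $\cE(z')\simeq\cE(z)$, and \eqref{E:mu} follows. At a bad point the first line is clear. For the second line we use $|F''|\lesssim\delta$ and $D\lesssim K|p|$ if $D\ge K^{-1}$, and $|F'''|\lesssim K^2\delta$ if $D<K^{-1}$. This proves the claim.

In the case (G) we have $|v|\simeq|p|\gtrsim\rho^2\ge\beta$ at bad points by \eqref{E:Par}. Thus, at all points,
\begin{align} \label{E:mup}
\mu(p^2+\beta|p|)\lesssim\delta v^2+\beta^2\cE,\qquad \mu|\nabla p|^2\lesssim\delta(|\nabla v|^2+v^2)+\beta^2\cE.
\end{align}
We also need a better bound near the equator. We have $|F_\pm''|\lesssim\delta_1$ below $Z(\pm1/2)$, and $|F_\pm'|\lesssim\eps K\le\delta_1$ everywhere. Hence $|F_\pm'(\xi)|\lesssim\delta_1(\xi-Z(\pm\rho))_+$, and \eqref{E:Zmono} gives
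\begin{align} \label{E:Eq}
|v||F_\pm'(\zeta)|+|F_\pm(\zeta)|\lesssim\delta_1v^2\,\mathbf 1_{\{|v|\ge c\rho^2\}}\qquad\text{for }|z|\le\rho/2.
\end{align}

\textbf{Step 4:} the energy-Casimir functional. Let
\begin{align*}
\mathcal A=\frac12(v,Bv)-\mathcal I+(p,g^\flat),\qquad \mathcal I=\sum_\pm\int_{S^2}\chi_\pm\int_Z^\zeta(\zeta-\xi)F_\pm''(\xi)\,d\xi.
\end{align*}
By \eqref{E:Orth} and $Bv=Bw-g$, the first term has the derivative $\nu(Av,Bv)+(\cN,g)$. When we differentiate $\mathcal I$, the contribution of $\cN$ is
\begin{align*}
-\sum_\pm\int_{S^2}\chi_\pm\bigl(F_\pm'(\zeta)-F_\pm'(Z)\bigr)\cN=\mathcal F+(\cN,g^\sharp),\qquad \mathcal F=\sum_\pm\int_{S^2}F_\pm(\zeta)\{\Psi,\chi_\pm\}.
\end{align*}
Since $g-g^\sharp-g^\flat$ is constant on $S^2$, the terms containing $\cN$ cancel. We obtain
\begin{align} \label{E:dA}
\dot{\mathcal A}=\nu(Av,Bv)-\mathcal B-\mathcal F+\nu(Ap,g^\flat)+(p,\partial_tg^\flat),
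\end{align}
where
\begin{multline*}
\mathcal B=\sum_\pm\int_{S^2}\chi_\pm\biggl[\int_Z^\zeta(\zeta-\xi)\partial_tF_\pm''(\xi)\,d\xi+\bigl(F_\pm'(\zeta)-F_\pm'(Z)-F_\pm''(Z)p\bigr)\partial_tZ\\
+\nu\bigl(F_\pm'(\zeta)-F_\pm'(Z)\bigr)(Ap+f)\biggr].
\end{multline*}
We integrate the term with $\Delta p$ by parts, using
\begin{align*}
\nabla\bigl(F'(\zeta)-F'(Z)\bigr)=F''(\zeta)\nabla p+\bigl(F''(\zeta)-F''(Z)\bigr)\nabla Z.
\end{align*}
Then \eqref{E:mu} gives $|\mathcal I|\lesssim\int_{S^2}\mu p^2$ and
\begin{align} \label{E:Bulk}
|\mathcal B|\lesssim\nu\int_{S^2}\mu\bigl(K^2p^2+|\nabla p|^2+|p||f|\bigr)+\nu\sum_\pm\int_{S^2}|F_\pm'(\zeta)||\nabla\chi_\pm||\nabla p|.
\end{align}

\textbf{Step 5:} conclusion in the case (D). Here $f$, $g^\flat$, $\nabla\chi_\pm$, and $\mathcal F$ vanish, $k$ is a multiple of $\Omega$, and $k(t_0)=0$. Since $(\cN,\zeta)=0$,
\begin{align*}
\frac d{dt}\left(a(k,\Omega)+(p,W)+\frac12\|p\|^2\right)=\nu(Ap,Z+p)+(p,\partial_tZ).
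\end{align*}
The right-hand side is at most $C\nu(\|k\|+\|\nabla p\|\|\nabla W\|+\|\nabla p\|^2)$ in absolute value. By \eqref{E:Crude} and Gronwall's inequality, $\sup\|k\|\le C_M\eps(X+\sup\|k\|)$ with $C_M$ depending only on $M$. Hence $\sup\|k\|\le X$ if $\eps_M$ is small. Integrating \eqref{E:dA} and using \eqref{E:Coer} and \eqref{E:Bulk}, we get $X^2\lesssim\|v(t_0)\|^2+M\delta X^2$. Since $\delta\le c_M^3$, the last term is absorbed if $c_M$ is small.

\textbf{Step 6:} conclusion in the case (G). By \eqref{E:Eq} and $\delta_1\rho^{-1}\le K\delta$, the last integrand in \eqref{E:Bulk} is at most $CK\delta|v|(|\nabla v|+|v|)$. The function $g^\flat$ is zonal and supported in $|z|\le2\rho$, and \eqref{E:W} gives
\begin{align*}
\|g^\flat\|+K^{-1}\|\nabla g^\flat\|+(\nu K^2)^{-1}\|\partial_tg^\flat\|\lesssim\eps(K\rho)^{1/2}=\eps^{1+\kappa/2}.
\end{align*}
We integrate \eqref{E:dA} and use \eqref{E:Crude}, \eqref{E:mup}, \eqref{E:Bulk}, and $\nu\int\|f\|\,dt\lesssim\beta$. The result is
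\begin{align} \label{E:X}
X^2\lesssim\|v(t_0)\|^2+M\bigl(\delta X^2+\beta^2\|\cE\|_{L^1}+\eps^{2+\kappa/2}\bigr)+\int|\mathcal F|\,dt.
\end{align}

It remains to estimate the flux $\mathcal F$ across the equator. Let $L=\eps^{-1/4}$. At each point, one of $|v_{>L}|$ and $|v_{\le L}|$ is at least $|v|/2$. Since $v_{>L}=u_{>L}$, it follows that
\begin{align*}
v^2\,\mathbf 1_{\{|v|\ge c\rho^2\}}\lesssim|u_{>L}|^2+\rho^{-8}|v_{\le L}|^6.
\end{align*}
We have $K^2\beta(t_1)\le1$ by \eqref{E:Par}, and $\rho^{-8}L^2\eps^4\le\eps^{1/6-8\kappa}K^{-2}$. Thus \eqref{E:High}, \eqref{E:L6}, and \eqref{E:Crude} yield
\begin{align*}
\int\!\!\int_{\{|z|\le1/2\}}v^2\,\mathbf 1_{\{|v|\ge c\rho^2\}}\,dt\lesssim\frac{\eps^{2+1/10}}{\nu K^2}.
\end{align*}
Next, $|\{\Psi,\chi_\pm\}|\lesssim\rho^{-1}|\partial_\varphi\Psi|$ and $\partial_\varphi\Psi=\partial_\varphi(\ell-h/6+\Delta^{-1}w)$. We split $w$ at the degree $\eps^{-10}$. By \eqref{E:Vel}, \eqref{E:f}, and Lemma \ref{L:Shape}, $\partial_\varphi\Psi$ is the sum of a function bounded by $C\beta$ and a function with $L^2$-norm at most $C\eps^{11}$. For the latter we use $\|v\|_{L^4}\lesssim\|\nabla v\|$. By \eqref{E:Eq},
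\begin{align*}
\int|\mathcal F|\,dt\lesssim\frac{\delta_1}{\rho\nu}\left(\frac{\beta\eps^{2+1/10}}{K^2}+\eps^{13}\right)\lesssim\frac{\eps^{3+1/10+4/7-3\kappa}K^{13/14}}{\nu}\le\eps^{2+1/35-4\kappa}.
\end{align*}
The last inequality uses $K\le\eps^{-1/3}$ and $\nu\ge\eps^{4/3+\kappa}$. We insert this and \eqref{E:Par} into \eqref{E:X}. Since $\delta\le c_M^3+\eps^{1/6-3\kappa}$, the lemma follows for small $c_M$ and $\eps_M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Exp}]
Let $\tau=M/(\nu K^2)$, and suppose that Lemma \ref{L:Arnold} applies on $[t_0,t_0+\tau]$. We have $u=\Q\tilde w$ and $\|\tilde w\|^2\le\|u\|^2+K^{-2}\|\nabla\tilde w\|^2$. In the case (G), \eqref{E:Par} gives $K^4\beta(t_0+\tau)^2\eps^2\lesssim r_\eps$. Hence \eqref{E:NL} and Lemma \ref{L:Arnold} imply
\begin{align*}
\frac1\tau\int_{t_0}^{t_0+\tau}\|\tilde w\|^2\,dt\lesssim\frac1M\bigl(\|\tilde w(t_0)\|^2+r_\eps\bigr).
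\end{align*}
We pick a time $t'\in[t_0,t_0+\tau]$ at which $\|\tilde w\|^2$ does not exceed this average, and apply Lemma \ref{L:Arnold} on $[t',t_0+\tau]$. The implied constants do not depend on $M$. So we can fix an absolute constant $M$ such that
\begin{align*}
\|\tilde w(t_0+\tau)\|^2\le\tfrac12\|\tilde w(t_0)\|^2+Cr_\eps.
\end{align*}
We iterate this inequality and use Lemma \ref{L:Arnold} on the last incomplete interval. This gives
\begin{align} \label{E:Iter}
\|u(t)\|^2\le\|\tilde w(t)\|^2\lesssim e^{-c\nu K^2t}\eps^2+r_\eps,
\end{align}
provided that (D) holds, or that (G) holds with $t_1=t$.

For (1) we take $\delta_0=10^{-4}$. Then $\eps\le\nu^{3/4-\delta_0}$ implies $\nu\ge\eps^{4/3+\kappa}$. Given $0<t\le t_*$, let
\begin{align*}
K=\min\{\nu^{-1/4},\,c_M\eps^{-1/3},\,(\eps^\kappa\nu t)^{-1/2}\}\ge1.
\end{align*}
Then (G) holds and $\nu K^2t\gtrsim\min\{t/T,\eps^{-\kappa}\}$. Since $r_\eps\le\eps^{2+2\delta_0}$, \eqref{E:Iter} gives (1).

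For (2) we take $K=\min\{\nu^{-1/4},c_M\eps^{-1/3}\}$, so that $\nu K^2\simeq1/T$. Then \eqref{E:Iter} gives the claim for $t\le\nu^{-1}$. In the dihedral case the restriction $t\le\nu^{-1}$ was used only to ensure $a\ge e^{-4}$ and $\|h\|\lesssim\eps$. If $\sigma=1$, then $a=1$ and \eqref{E:h0} holds for all times. Since $h=\cP_0h$, a continuity argument gives $\|h\|\lesssim\eps$ for all times. Hence \eqref{E:Iter} holds for all $t\ge0$.
\end{proof}

\section{Optimality of the dissipation time} \label{S:Low}
The last section contains the proof of Theorem \ref{T:Low}. We work with \eqref{E:NS} in the fixed frame.

Let $r>0$ be small and let $r^4/\nu$ be large. Let $m$ be the smallest multiple of $3$ with $2^{m/2}\ge r^4/\nu$, so that $m$ is large as well. We set
\begin{align*}
t_1=\frac{r^2}{\nu m^5},\qquad y=\frac{1-z}{r^2},\qquad \varrho=\tan\frac\theta2,\qquad d=\frac{\{1-z+r^2(1+z)\}^2}{2\lambda_mr^2}\ge\frac{2r^2}{\lambda_m}.
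\end{align*}
Fix a smooth compactly supported function $\chi\colon[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,100]$ and $|y\chi'|+|y^2\chi''|\le1/20$. A slowly varying function of $\log y$ will do. Let $U_0$ be the odd function of $z$ given for $z\ge0$ by
\begin{align*}
U_0=z+(1+d-z)\chi(y).
\end{align*}
Let $Z$ be the zonal solution of the equation in \eqref{E:NS} with initial value $Z_0=-\partial_z((1-z^2)U_0)$. We write $U=-\partial_z\Delta^{-1}Z$ for its angular velocity, so that $U(0)=U_0$, and $P=\partial_zZ$.

\begin{lemma} \label{L:Base}
We have $\|Z_0-\Omega\|\lesssim r^3$. For $0\le t\le t_1$ we have $U/z\simeq1$, $P/z\simeq1$, and
\begin{align} \label{E:Base}
\nu^{-1}|\partial_t(U/z)|+r^{-1}|\nabla(U/z)|\lesssim1,\qquad \nu^{-1}|\partial_t(P/z)|+r^{-1}|\nabla(P/z)|\lesssim r^{-2}.
\end{align}
On the cap $y\le100$ we also have $|U-1-d|\lesssim r^2m^{-5}$ and $|P-2|\lesssim m^{-2}$.
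\end{lemma}

\begin{proof}
For $z\ge0$, each of $r^{-2}(Z_0-\Omega)$, $r^{-2}(U_0/z-1)$, and $P(0)/6z-1$ is a function of $y$ supported in the support of $\chi$, with uniformly bounded derivatives. This gives the first claim. On the support of $\chi$,
\begin{align*}
P(0)=6-4\chi-8y\chi'-2y^2\chi''+O(r^2+m^{-2}),
\end{align*}
so $1\le P(0)/z\le7$ everywhere. For $y\le100$ we have $U_0=1+d$, and therefore $P(0)=2+O(m^{-2})$.

Both $q=U/z$ and $q=P/6z$ are even in $z$ and solve
\begin{align*}
\partial_tq=\nu(\mathcal Dq-4q+4\sigma),\qquad \mathcal D=(1-z^2)\partial_z^2+(2/z-6z)\partial_z.
\end{align*}
The operator $\mathcal D$ is the Laplacian of $S^6\subset\mathbb R^3\times\mathbb R^4$ acting on functions of $z=|x'|$, $x'\in\mathbb R^3$. Its heat semigroup commutes with $\mathcal D$ and increases neither the supremum norm nor the Lipschitz constant. This gives \eqref{E:Base}. The remaining claims follow by integration in time.
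\end{proof}

The next lemma provides an approximate eigenfunction of the adjoint of the linearized Euler operator at $Z(t)$.

\begin{lemma} \label{L:Quasi}
There are $\mu(t)\in\mathbb R$ and $\Phi(t)\in\cP_m\cY$, $0\le t\le t_1$, such that
\begin{gather*}
\|\Phi\|\simeq1,\qquad \|\nabla\Phi\|\lesssim m^2r^{-1},\qquad \|\partial_t\Phi\|\lesssim\nu m^3r^{-2},\\
\|\Phi\|_{L^2(z\le0)}+r^{-2}\|U\Phi+\Delta^{-1}(P\Phi)-\mu\Phi\|\lesssim2^{-m/2}.
\end{gather*}
\end{lemma}

\begin{proof}
All operators in this proof act on $\cP_mL^2(S^2)=\cP_m\cY$. For smooth $\psi$ in this space,
\begin{align*}
\mathrm{Re}\left(-\Delta\psi,\frac\psi{\sin^2\theta}\right)=\left\|\nabla\frac\psi{\sin\theta}\right\|^2-\left\|\psi\nabla\frac1{\sin\theta}\right\|^2\ge(m^2-1)\left\|\frac\psi{\sin^2\theta}\right\|^2.
\end{align*}
Hence, in the operator norm,
\begin{align} \label{E:Rel}
\|(\sin\theta)^{-2}\Delta^{-1}\|=\|\Delta^{-1}(\sin\theta)^{-2}\|\lesssim m^{-2}.
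\end{align}

Consider first $\mathcal H_0=1+d+2\Delta^{-1}$. The conformal map $\varrho\mapsto\varrho/r$ pulls the round metric back to $2/(\lambda_md)$ times the round metric. So the compact operator $\mathcal K=2d^{-1/2}(-\Delta)^{-1}d^{-1/2}$ has the simple eigenvalues $\lambda_m/\lambda_n$, $n\ge m$. We have $\mathcal H_0-1=d^{1/2}(I-\mathcal K)d^{1/2}$ and $1-\lambda_m/\lambda_{m+1}=2/(m+2)$. By the min-max principle, $1$ is a simple eigenvalue of $\mathcal H_0$, and the rest of the spectrum lies above $1+cr^2m^{-3}$.

Take a smooth cutoff $\eta(y)$ equal to one for $y\le50$ and to zero for $y\ge100$. Put
\begin{align*}
\tilde U=1+d+\eta(U-1-d),\qquad \tilde P=2+\eta(P-2),\qquad \mathcal H(t)=\tilde U+\tilde P^{1/2}\Delta^{-1}\tilde P^{1/2}.
\end{align*}
Since $\sin\theta\lesssim r$ on the support of $\eta$, Lemma \ref{L:Base} and \eqref{E:Rel} give $\|\mathcal H-\mathcal H_0\|\lesssim r^2m^{-4}$ and $\|\partial_t\mathcal H\|\lesssim\nu$. Thus the self-adjoint operator $\mathcal H(t)$ has a simple eigenvalue $\mu(t)=1+O(r^2m^{-4})$, at distance at least $cr^2m^{-3}$ from the rest of its spectrum. We write a normalized eigenfunction as $\tilde P^{1/2}\Phi$, with $e^{-im\varphi}\Phi$ real and of class $C^1$ in $t$. Then $\|\Phi\|\simeq1$, and differentiation of the eigenvalue equation gives $\|\partial_t\Phi\|\lesssim\nu m^3r^{-2}$.

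Let $\psi=(\tilde U-\mu)\Phi=-\Delta^{-1}(\tilde P\Phi)$. Since $\tilde U-\mu=d(1+O(m^{-2}))$, in the variable $x=\log\varrho$ we have
\begin{align*}
\partial_x^2\psi=(m^2-V)\psi,\qquad V=\frac{\tilde P\sin^2\theta}{\tilde U-\mu}=\lambda_m\left(\frac{2r\varrho}{r^2+\varrho^2}\right)^2\bigl(1+O(m^{-2})\bigr).
\end{align*}
For $\varrho\ge2r$ we have $V\le3m^2/4$. The function $\psi$ is bounded, so the maximum principle gives $|\psi|\le\|\psi\|_{L^\infty}(2r/\varrho)^{m/2}$ there. Since $m\ne0$, we have $\|\psi\|_{L^\infty}\le\|\nabla\psi\|$ by \cite[Lemma 2.4]{Miu21}. Therefore
\begin{align*}
\|\nabla\psi\|^2=(\tilde P\Phi,\psi)\lesssim\|\psi\|\lesssim r\|\psi\|_{L^\infty}\le r\|\nabla\psi\|.
\end{align*}
It follows that $\|\nabla\psi\|\lesssim r$ and
\begin{align} \label{E:Agmon}
|\Phi|\lesssim m^2r^{-1}(2r/\varrho)^{m/2},\qquad \varrho\ge2r.
\end{align}
We have $|\nabla d|\lesssim d/r$, and $|\nabla(\tilde U-d)|\lesssim r$ by Lemma \ref{L:Base}. Differentiating $\Phi=\psi/(\tilde U-\mu)$, we get $\|\nabla\Phi\|\lesssim m^2r^{-1}$.

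Finally,
\begin{align*}
U\Phi+\Delta^{-1}(P\Phi)-\mu\Phi=(U-\tilde U)\Phi+\Delta^{-1}\bigl((P-\tilde P)\Phi\bigr).
\end{align*}
Both differences vanish for $\varrho\le5r$, and elsewhere $|U-\tilde U|+\sin^2\theta\,|P-\tilde P|\lesssim r^2(\varrho/r)^4$. By \eqref{E:Agmon},
\begin{align*}
\|(\varrho/r)^4\Phi\|_{L^2(\varrho\ge5r)}\lesssim m^2(2/5)^{m/2}\lesssim2^{-m/2}.
\end{align*}
Together with \eqref{E:Rel}, this proves the last assertion of the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Low}]
Let $r=c_2\eps^{1/3}$ with a small absolute constant $c_2$. By the assumption on $\eps$, the number $r$ is small and $r^4/\nu$ is large. Moreover $t_1\gtrsim T\{\log(\eps^{4/3}/\nu)\}^{-5}$. Let $\iota$ be the rotation by $\pi$ about the $x_1$-axis, and set
\begin{align*}
b=\frac\nu{r\log(1/r)},\qquad v_0=b\bigl(\mathrm{Re}\,\Phi(0)+(\mathrm{Re}\,\Phi(0))\circ\iota\bigr),\qquad \omega_0=Z_0-\Omega+v_0.
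\end{align*}
Then $\omega_0$ is dihedral. Since $b\le r^3$, it satisfies \eqref{E:Data} if $c_2$ is small. We have $\Q\omega_0=v_0$, and Lemma \ref{L:Quasi} gives $\|v_0\|\simeq|(v_0,\Phi(0))|\simeq b$.

The function $v=\zeta-Z$ is invariant under the rotation by $2\pi/m$ about $\be_3$. With $v_{\ne}=v-\cP_0v$, it solves
\begin{align} \label{E:v}
\partial_tv+P\partial_\varphi\left(\frac UPv+\Delta^{-1}v_{\ne}\right)+\{\Delta^{-1}v,v\}=\nu Av.
\end{align}
Let $N^2=((U/P)v,v)+(\Delta^{-1}v_{\ne},v_{\ne})$. The second term is at most $m^{-2}\|v\|^2$ in absolute value, so $N\simeq\|v\|$. We test \eqref{E:v} with $(U/P)v+\Delta^{-1}v_{\ne}$. The linear transport term drops out, and \eqref{E:Base} gives
\begin{align*}
\frac d{dt}N^2+c\nu\|\nabla v\|^2\lesssim\bigl(\nu r^{-2}+r^{-1}\|\nabla\Delta^{-1}v\|_{L^\infty}\bigr)\|v\|^2.
\end{align*}
By \eqref{E:Bern} and \eqref{E:Vel},
\begin{align} \label{E:vinf}
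\|\nabla\Delta^{-1}v\|_{L^\infty}\lesssim\|v\|\log(1/r)+r\|\nabla v\|.
\end{align}
As long as $\|v\|\le mb$, Young's inequality therefore yields
\begin{align*}
\frac d{dt}N^2+\frac c2\nu\|\nabla v\|^2\lesssim m^2\nu r^{-2}N^2.
\end{align*}
Since $m^2\nu r^{-2}t_1=m^{-3}$ and $m$ is large, a continuity argument shows that
\begin{align} \label{E:vb}
\sup_{[0,t_1]}\|v\|^2+\nu\int_0^{t_1}\|\nabla v\|^2\,dt\lesssim b^2.
\end{align}

Now we test \eqref{E:v} with $\Phi$. By Lemma \ref{L:Quasi},
\begin{multline*}
\left|\left(\frac d{dt}+im\mu\right)(v,\Phi)\right|\lesssim\bigl(mr^22^{-m/2}+\nu m^3r^{-2}\bigr)\|v\|\\
+m^2r^{-1}\bigl(\nu\|\nabla v\|+\|\nabla\Delta^{-1}v\|_{L^\infty}\|v\|\bigr).
\end{multline*}
By \eqref{E:vinf}, \eqref{E:vb}, and $2^{-m/2}\le\nu/r^4$, the integral of the right-hand side over $[0,t_1]$ is at most $Cm^{-1/2}b$. Since $\mu$ is real and $m$ is large, we get $|(v(t),\Phi(t))|\gtrsim b$ on $[0,t_1]$. Finally, $\Phi\in\cY$ and $\Q\zeta=\Q v$. Hence $\|\Q\zeta(t)\|\gtrsim b\simeq\|\Q\omega_0\|$ for $0\le t\le t_1$.
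\end{proof}

\end{document}
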